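\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Park}{\mathsf{Park}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\PPP}{\mathcal{P}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Parking spaces from a slit plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an irreducible real reflection group, and let $C$ be the cyclic
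group generated by a Coxeter element. Armstrong, Reiner and Rhoades
conjectured that their noncrossing and algebraic parking spaces agree as
$W\times C$-sets, and proved various forms of this one type at a time. We
give a single short proof for all $W$. It has these features:
\begin{itemize}
\item It produces an equivariant bijection, by solving a boundary value
problem on a slit plane.
\item It needs no classification, no Hecke or Cherednik algebras, and no
prior count of noncrossing partitions or factorizations.
\item It gives the weak and intermediate versions of the conjecture in every
type, and the strong version whenever the parking locus is reduced.
\end{itemize}
Reducedness is automatic in rank at most two. An example shows that it can
fail in rank three.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an irreducible finite real reflection group of rank $n$, with
Coxeter element $c$ of order $h$, and let $C=\langle c\rangle$. Our aim is
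to explain directly why two sets attached to $W$ by Armstrong, Reiner and
Rhoades \cite{ARR} carry the same action of $W\times C$.

\subsection{The parking conjecture}
The first set, $\Park^{NC}_W$, consists of cosets of noncrossing parabolic
subgroups. The second, $V^\Theta$, consists of the fixed points of a
$W$-equivariant polynomial map $\Theta$ of degree $h+1$. The Main Conjecture
of \cite{ARR} says that they are isomorphic $W\times C$-sets for every
suitable $\Theta$ (the {\sf strong} version), or for some $\Theta$ (the
{\sf intermediate} version), or at least that the associated representations
are isomorphic (the {\sf weak} version).

That paper proves the strong version in rank $\leq 2$ and the intermediate
version in types $B/C$ and $D$. It proves the weak version in type $A$ by
enumeration, and in types $H_3,H_4,F_4,E_6$ by computer. Rhoades
\cite{Rhoades} proved the intermediate version in type $A$, and showed that
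the intermediate version always implies the strong one for generic $\Theta$.
For the action of $W$ alone, Douvropoulos and Josuat-Verg\`es completed the
character formula in types $E_7,E_8$ \cite{DJV} and gave a case-free approach
through recursions \cite{DJV2}. Rational noncrossing parking objects were
counted with Hecke algebra traces in \cite{GLTW}, and are developed further
in the recent preprint \cite{Chataland}.\footnote{We have seen only excerpts
of \cite{Chataland}, and so cannot compare its results or methods with ours
in full. What we offer here is a proof; we claim no priority for the
statements.}

\subsection{The method and its sources}
A noncrossing partition is a factorization $c=u\cdot u^{-1}c$ in which the
fixed spaces of the two factors span the reflection representation $V$. We
show that it is the monodromy of a unique $V$-valued algebraic function,
branched over $0,-1,\infty$ and suitably normalized at $\infty$. The value
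of this function at $0$ is the corresponding point of $V^\Theta$. Uniqueness
comes from Liouville's theorem and existence from the Mittag-Leffler theorem.

The setting is not new. The matrix $U$ below goes back to Saito
\cite{Saito}. In Dubrovin's language \cite{Dubrovin} it is multiplication by
the Euler field, and our $\Theta$ lifts a multiple of the square of that
field. The eigenvalues of $U$ define the Lyashko--Looijenga map, whose fibers
are matched with factorizations of $c$ by the trivialization theorem of
Bessis \cite{Bessis}, extending work of Looijenga and Deligne. The idea of
placing the parking conjecture in Bessis's framework is due to Gordon and
Ripoll, in work reported by Douvropoulos \cite{Douvropoulos}.

Bessis's proof of the trivialization theorem compares the degree of that map
with the number of reduced reflection factorizations of $c$, and uses the
transitivity of the Hurwitz action. We use none of these results. The
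simplification is that the function theory in
Section~\ref{existence-section} constructs the required points outright, so
that the enumeration becomes a corollary.

\section{Definitions and Main Theorem}

Regard $W$ as a subgroup of $O_n(\RR)$ acting on $V=\CC^n$, and put
$\omega=e^{2\pi i/h}$. Write $V^w$ and $V^H$ for the fixed spaces of an
element and a subgroup, and $W_x$ and $W_X$ for the pointwise stabilizers of
a point and a subspace. A point is {\sf regular} if it lies on no reflecting
hyperplane.

\subsection{Classical facts}
From the theory of reflection groups \cite[\S1.12 and Ch.~3]{Humphreys} we
take the following.
\begin{itemize}
\item The ring $\CC[V]^W$ is freely generated by homogeneous polynomials
$f_1,\ldots,f_n$, with $f_1=\frac12\sum x_i^2$. Their degrees satisfy
$2\le d_i<d_n=h$ for $i<n$, and $\sum(d_i-1)=nh/2$. The map
$f=(f_1,\ldots,f_n):V\to\CC^n$ is proper and surjective, and its fibers are
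the $W$-orbits.
\item The Jacobian matrix $J=(\partial f_i/\partial x_j)$ is invertible
exactly at the regular points, and $W$ acts freely on these. So on the
regular points $f$ is a covering map with group $W$. Every $W$-alternating
polynomial is $\det J$ times an invariant.
\item One has $V^c=0$, and there is a regular vector $v$ with
$cv=\omega^{-1}v$.
\end{itemize}
Since $f_i(v)=f_i(cv)=\omega^{-d_i}f_i(v)$, we have $f_i(v)=0$ for $i<n$.
Rescale $v$ so that
$$
f(v)=\ee:=(0,\ldots,0,1)^T.
$$
Beyond elementary complex analysis, the only analytic input is the
{\sf Mittag-Leffler theorem} \cite[Theorem~18.2]{Forster}: finitely many
principal parts $\mu$ on a compact Riemann surface are those of a meromorphic
function if and only if $\sum\Res(\mu\alpha)=0$ for every holomorphic
$1$-form $\alpha$.

\subsection{Noncrossing parking functions}
For any $u\in W$ one has $V^u\cap V^{u^{-1}c}\subseteq V^c=0$, and so
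\begin{equation}\label{nc-inequality}
\dim V^u+\dim V^{u^{-1}c}\leq n.
\end{equation}
The set $NC(W)$ of {\sf noncrossing partitions} consists of those $u$ for
which equality holds. This is the usual interval $[1,c]$ in absolute order,
because the reflection length of $w$ is $n-\dim V^w$
\cite[Lemma~2]{Carter}. An element $u\in NC(W)$ is determined by its
{\sf noncrossing flat} $V^u$ \cite{BradyWatt}.

\begin{defn}[\cite{ARR}]
The set $\Park^{NC}_W$ consists of the pairs $[w,X]:=(wW_X,X)$, with
$w\in W$ and $X$ a noncrossing flat. The group $W\times C$ acts by
$(g,c^d).[w,X]=[gwc^{-d},c^dX]$.
\end{defn}

\subsection{The algebraic parking space}
By an {\sf hsop} we will always mean a $W$-equivariant polynomial map
$\Theta=(\theta_1,\ldots,\theta_n):V\to V$, homogeneous of degree $h+1$,
that vanishes only at $0$. Let $(g,c^d)\in W\times C$ act on $V$ as
$\omega^dg$. This action commutes with $\Theta$.

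\begin{defn}[\cite{ARR}]
The {\sf algebraic parking space} is the $W\times C$-module
$$
\Park^{alg}_W=\CC[V]/(\Theta-\xx)
:=\CC[V]/(\theta_1-x_1,\ldots,\theta_n-x_n).
$$
The zero set of $(\Theta-\xx)$ is the {\sf parking locus}
$V^\Theta=\{x:\Theta(x)=x\}$.
\end{defn}

The equations $\Theta(x)=x$ have no solutions at infinity, so by B\'ezout's
theorem $\Park^{alg}_W$ has dimension $(h+1)^n$. Thus $V^\Theta$ has at most
$(h+1)^n$ points. Equality holds exactly when every $x\in V^\Theta$ is
{\sf simple}, meaning that $d\Theta_x-I$ is invertible. In that case we call
$V^\Theta$ {\sf reduced}.

\subsection{A distinguished map}
Since $J(wx)=J(x)w^{-1}$, the entries of $JJ^T$ are invariants. Their degrees
$d_i+d_j-2$ are less than $2h$. In terms of $y=f(x)$ we may therefore write
$$
JJ^T=A_0+y_nA,
$$
where the matrices $A_0$ and $A$ are polynomial in $y_1,\ldots,y_{n-1}$.

Replacing $x$ by $tx$ turns $J$ into $DJ$ and $A$ into $t^{-h}DAD$, where
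$D=\mathrm{diag}(t^{d_i-1})$. As $\det D^2=t^{nh}$, the polynomial $\det A$
is constant. Also $A_0(0)=0$, because $J(0)=0$. Evaluating at $x=v$ now gives
$\det A=\det J(v)^2\neq0$. Hence $A^{-1}$ has polynomial entries.

\begin{defn}
Define polynomial matrices $U(y)$, $K(x)$ and a map $\Theta_0:V\to V$ by
$$
U=A_0A^{-1}+y_nI,\qquad K=J^TA^{-1},\qquad \Theta_0(x)=KJx.
$$
In a formula evaluated at $x\in V$, the letter $U$ means $U(f(x))$. Put
$$
\PPP=\{x\in V:\text{every eigenvalue of $U(f(x))$ is $0$ or $1$}\}.
$$
\end{defn}

The scaling rules above show that $\Theta_0$ is homogeneous of degree $h+1$.
Since $K(wx)=wK(x)$, it is also $W$-equivariant. By construction,
\begin{equation}\label{U-basics}
JK=U,\qquad U(y+s\ee)=U(y)+sI,\qquad
\det U(f(x))\neq0\iff x\text{ is regular}.
\end{equation}
The rule $K(wx)=wK(x)$ puts the columns of $K(x)$ in $V^{W_x}$, whence
\begin{equation}\label{rank-bound}
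\rank U(f(x))\leq\rank K(x)\leq\dim V^{W_x}.
\end{equation}
Finally, the first column of $J^T$ is $x$, so the first column of $JJ^T$ is
$Jx=(d_1y_1,\ldots,d_ny_n)^T$. Hence the first column of $A$ is $h\ee$.
Comparing first columns in $J^T=KA$ gives
\begin{equation}\label{Theta-formula}
x=hK\ee,\qquad\text{and so}\qquad \Theta_0(x)=hKU\ee.
\end{equation}

\subsection{A boundary value problem}
Let $S$ be the plane slit along $(-\infty,0]$, with both edges of the slit
included. Formally, $S$ consists of the closed upper and lower half-planes
glued along $[0,\infty)$. Each $s<0$ has an upper copy $s_+$ and a lower copy
$s_-$ in $S$, while $0_+=0_-=0$.

A {\sf branch} is a continuous map $\varphi:S\to V$ that is holomorphic off
the slit. For $s\le0$ write $\varphi_\pm(s)=\varphi(s_\pm)$. For example, the
principal root gives a branch $\varphi(s)=s^{1/h}v$, and it satisfies
$\varphi_-=\omega^{-1}\varphi_+=c\varphi_+$.

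\begin{defn}
For $u\in W$, a {\sf $u$-solution} is a branch $\varphi$ such that
$\varphi(s)-s^{1/h}v$ is bounded and
\begin{equation}\label{jumps}
\varphi_-=u\varphi_+\ \text{ on }[-1,0],\qquad
\varphi_-=c\varphi_+\ \text{ on }(-\infty,-1].
\end{equation}
\end{defn}

\subsection{The Main Theorem}
The following is the intermediate version of the conjecture, with both the
hsop and the bijection specified.

\begin{maintheorem}
For every irreducible real reflection group $W$, the map $\Theta_0$ is an
hsop, and $V^{\Theta_0}$ has $(h+1)^n$ distinct points. Each $u\in NC(W)$ has
a unique $u$-solution $\varphi_u$, and
$$
F:\Park^{NC}_W\longrightarrow V^{\Theta_0},\qquad
[w,V^u]\longmapsto w\varphi_u(0)
$$
is a $W\times C$-equivariant bijection.
\end{maintheorem}

It is the conjunction of three propositions, which are proved in
Sections~\ref{existence-section}, \ref{bijection-section}
and~\ref{reduced-section}.

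\begin{proposition}\label{existence}
Each $u\in NC(W)$ has exactly one $u$-solution $\varphi_u$.
\end{proposition}

\begin{proposition}\label{bijection}
The formula for $F$ defines a $W\times C$-equivariant bijection
$\Park^{NC}_W\to\PPP$, and $\Theta_0$ fixes each point of $\PPP$.
\end{proposition}

\begin{proposition}\label{reduced}
The map $\Theta_0$ vanishes only at $0$. Each of its fixed points lies in
$\PPP$ and is simple.
\end{proposition}

\begin{example}
In rank one, $c=-1$, $U=f=x^2/2$ and $\Theta_0(x)=x^3/2$. With $v=\sqrt2$,
the two solutions are $\varphi_c(s)=\sqrt{2s}$ and
$\varphi_1(s)=\sqrt{2(s+1)}$. The orbits of their values at $0$ are $\{0\}$
and $\{\pm\sqrt2\}$, which make up $V^{\Theta_0}$.
\end{example}

\begin{example}
For the symmetric group $\mathfrak S_m$, view $x\in V$ as the list of roots of
$Q(z)=\prod(z-x_i)$, where $\sum x_i=0$. Take the $f_i$ to be the negatives of
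the coefficients of $z^{m-2},\ldots,z^0$. Adding $s\ee$ replaces $Q$ by
$Q-s$, so $x\in\PPP$ exactly when the critical values of $Q$ lie in
$\{0,-1\}$. Here $F$ is a form of the classical correspondence between plane
trees and polynomials with at most two critical values. For $m=3$ the
polynomials are $z^3$, $z^3-1$, and $z^3-3az-\frac12$ with $16a^3=1$.
Ordering their roots gives $1+6+3\cdot3=16$ points.
\end{example}

\section{Consequences of the Main Theorem}

Before giving the proof, we pass from $\Theta_0$ to other hsops. This
recovers every case of the conjecture proved in \cite{ARR}.

\subsection{First consequence: the weak version}

\begin{corollary}
For every $W$ and every hsop $\Theta$, the $W\times C$-modules
$\Park^{alg}_W$ and $\CC[\Park^{NC}_W]$ are isomorphic.
\end{corollary}

\begin{proof}
For $\Theta_0$, the first module is the space of functions on
$V^{\Theta_0}$, and the Main Theorem applies. It remains to see that the
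module does not depend on $\Theta$ (compare \cite[Proposition~2.11]{ARR}).

Let $B$ be a graded $W$-stable complement to the ideal
$(\theta_1,\ldots,\theta_n)$. A polynomial ring is free over any homogeneous
system of parameters, so $\CC[V]\cong\CC[\theta_1,\ldots,\theta_n]\otimes B$.
Thus $B$ has graded character $\det(1-q^{h+1}w)/\det(1-qw)$ and dimension
$(h+1)^n$. Since $C$ acts through the grading, the $W\times C$-module $B$ is
independent of $\Theta$. The congruences $\theta_i\equiv x_i$ and induction
on degree show that $B\to\CC[V]/(\Theta-\xx)$ is onto. The dimensions agree,
so it is an isomorphism.
\end{proof}

\subsection{Second consequence: the strong version for reduced loci}
Rhoades \cite{Rhoades} compared reduced loci by a continuity argument. One can
also just count fixed points.

\begin{corollary}\label{all-reduced}
If $\Theta$ is an hsop and $V^\Theta$ is reduced, then
$V^\Theta\cong\Park^{NC}_W$ as $W\times C$-sets. When $n\leq2$, this applies
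to every hsop.
\end{corollary}

\begin{proof}
Let $H$ be a subgroup of $W\times C$. Then $\Theta$ maps $V^H$ to itself. The
restriction still vanishes only at $0$ and still has simple fixed points. By
B\'ezout's theorem, $H$ fixes exactly $(h+1)^{\dim V^H}$ points of
$V^\Theta$. By Burnside's theorem on marks, a finite set with an action of a
finite group is determined by the number of points fixed by each subgroup.
Hence $V^\Theta\cong V^{\Theta_0}$.

Now let $\Theta$ be any hsop. On a line through $0$ that it preserves, it has
the form $t\mapsto at^{h+1}$ with $a\ne0$, and so has $h$ nonzero fixed
points. This settles $n=1$. For $n=2$, the polynomial $\det(x,\Theta(x))$ is
alternating of degree $h+2$, and so is a scalar multiple of $f_1\det J$.
Therefore $\Theta$ preserves the $h$ reflecting lines and the two non-real
lines $f_1=0$. This gives $1+h(h+2)=(h+1)^2$ distinct fixed points.
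\end{proof}

In particular, $(w,c^d)$ fixes $(h+1)^m$ noncrossing parking functions, where
$m$ is the multiplicity of $\omega^{-d}$ as an eigenvalue of $w$. The
applications in \cite[\S3]{ARR}, including the Catalan count and cyclic
sieving for $NC(W)$, thus follow with no case analysis.

The reducedness hypothesis cannot be dropped, so the unrestricted strong
version is false.

\begin{example}\label{counterexample}
Let $W=D_3\cong A_3$ act on $\CC^3$ by permutations and even sign changes, so
that $h=4$. Put
$$
\theta_i=x_i^3\left(\tfrac23p-x_i^2\right),\qquad p=x_1^2+x_2^2+x_3^2.
$$
If a zero of $\Theta$ had $k\geq1$ nonzero coordinates, each would have
square $\frac23p$. Then $p\neq0$ and $p=\frac{2k}3p$, which is impossible. So
$\Theta$ is an hsop. It fixes $x=(1,1,1)$. For a vector $\xi$ with
$\sum\xi_i=0$ one has $dp_x(\xi)=0$, and hence
$d\Theta_x(\xi)=(6-5)\xi=\xi$. Thus $x$ is not simple, and $V^\Theta$ has
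fewer than $5^3$ points.\footnote{This contradicts the strong version in type
$A_3$ announced in a footnote of \cite{ARR}. It also shows that the
multiplicity-one assertion for points on one-dimensional flats in
\cite[Proposition~2.13]{ARR} holds in general only within the flat, which is
where the proof there measures it.}
\end{example}

\section{Proof of Proposition~\ref{existence}}\label{existence-section}

We must solve the boundary value problem uniquely for each $u\in NC(W)$.
Uniqueness and existence both rest on the following lemma.

\begin{lemma}\label{liouville}
Let $\varphi$ be a branch satisfying \eqref{jumps} for some $u\in W$.
\begin{enumerate}
\item[(i)] If $\varphi$ is bounded, then $\varphi=0$.
\item[(ii)] If $\varphi$ is a $u$-solution, then
$f(\varphi(s))=f(\varphi(0))+s\ee$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{jumps}, the map $f\circ\varphi$ takes the same values on both edges
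of the slit. So it is continuous on $\CC$, and entire by Morera's theorem.

In case (i) it is constant by Liouville's theorem. Then $\varphi$ takes values
in one finite orbit, so it is constant too. Its value lies in $V^c=0$.

In case (ii), since $f(s^{1/h}v)=s\ee$ and all $d_i\le h$, the entire function
$f(\varphi(s))-s\ee$ is $O(|s|^{(h-1)/h})$ at infinity. Hence it is constant.
\end{proof}

\subsection{Uniqueness}
Apply Lemma~\ref{liouville}(i) to the difference of two $u$-solutions.

\subsection{Existence}
Take one sheet $\{w\}\times S$ for each $w\in W$, remove the points over $0$
and $-1$, and glue
$$
(w,s_-)\sim(wu,s_+)\ \text{ for }-1<s<0,\qquad
(w,s_-)\sim(wc,s_+)\ \text{ for }s<-1.
$$
The result is a finite unramified covering of $\CC\setminus\{0,-1\}$. Filling
in the punctures over $0,-1,\infty$ gives a compact Riemann surface $\Sigma$,
possibly disconnected. The group $W$ acts on $\Sigma$ by left multiplication
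on the labels of the sheets. The sheet labeled $1$ extends to a continuous map
from the closed disc $S\cup\{\infty\}$ to $\Sigma$.

\begin{lemma}\label{no-forms}
If $u\in NC(W)$, then $V$ does not occur in the $W$-module of holomorphic
$1$-forms on $\Sigma$.
\end{lemma}

This is an instance of the Chevalley--Weil formula, but a direct proof is
short.

\begin{proof}
As $V\cong V^*$, it suffices to show that a $V$-valued holomorphic $1$-form
$\alpha$ with $w^*\alpha=w\alpha$ for all $w$ must vanish. Integrating
$\alpha$ on the sheet labeled $1$ gives a branch $\psi$. It is bounded,
because it extends continuously to $S\cup\{\infty\}$. Since $u$ is
noncrossing, $V^u+V^{u^{-1}c}=V$. We can therefore choose the constant of
integration so that
$$
\psi(0)\in V^u\qquad\text{and}\qquad\psi_+(-1)\in V^{u^{-1}c}.
$$
By the gluing rules and the equivariance of $\alpha$, the function
$\psi_--u\psi_+$ is constant on $[-1,0]$, and $\psi_--c\psi_+$ is constant on
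$(-\infty,-1]$. The first constant is $(1-u)\psi(0)=0$. The second is then
$(u-c)\psi_+(-1)=0$. So $\psi$ satisfies \eqref{jumps}, and $\psi=0$ by
Lemma~\ref{liouville}(i). Thus $\alpha$ vanishes on one sheet, and by
equivariance on all of them.
\end{proof}

Over $|s|>1$ the formula $\mu(w,s)=s^{1/h}wv$ respects the gluing. It defines
an equivariant $V$-valued meromorphic function near the points over $\infty$.
Summing residues at these points gives a $W$-equivariant linear map
$$
\{\text{holomorphic $1$-forms on }\Sigma\}\longrightarrow V,\qquad
\alpha\longmapsto\sum\Res(\mu\alpha).
$$
This map is zero, by Lemma~\ref{no-forms} and the irreducibility of $V$.

Apply the Mittag-Leffler theorem to each coordinate of $\mu$ on each component
of $\Sigma$. It gives a $V$-valued meromorphic function $\Phi$ on $\Sigma$,
with poles only over $\infty$, such that $\Phi-\mu$ is holomorphic at the
points over $\infty$. Replacing $\Phi$ by $|W|^{-1}\sum_w w^{-1}\Phi\circ w$
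preserves these properties and makes $\Phi$ equivariant. Then
$\varphi(s)=\Phi(1,s)$ is a $u$-solution. \qed

\section{Proof of Proposition~\ref{bijection}}\label{bijection-section}

We go from solutions to points of $\PPP$, then back, and then check the
properties of $F$.

\subsection{From solutions to points}

\begin{lemma}\label{forward}
Let $u\in W$, let $\varphi$ be a $u$-solution, and put $x=\varphi(0)$. Then
$$
u\in NC(W),\qquad W_x=W_{V^u},\qquad x\in\PPP,\qquad \Theta_0(x)=x.
$$
\end{lemma}

\begin{proof}
Put $x'=\varphi_+(-1)$ and $U=U(f(x))$. By \eqref{jumps}, $u$ fixes $x$ and
$u^{-1}c$ fixes $x'$. By Lemma~\ref{liouville}(ii) and \eqref{U-basics},
$U(f(x'))=U-I$. So \eqref{rank-bound} and \eqref{nc-inequality} give
$$
n\leq\rank U+\rank(U-I)\leq\dim V^{W_x}+\dim V^{W_{x'}}
\leq\dim V^u+\dim V^{u^{-1}c}\leq n.
$$
Equality must hold at each step. The last equality says that $u\in NC(W)$.
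The third gives $V^{W_x}=V^u$, and hence $W_x=W_{V^u}$. The first gives
$\ker U\oplus\ker(U-I)=\CC^n$, so that $U(U-I)=0$ and $x\in\PPP$.

The second equality and \eqref{rank-bound} give $\rank K(x)=\rank U$. As
$U=JK$, it follows that $\ker K(x)=\ker U$. Now \eqref{Theta-formula} yields
$\Theta_0(x)-x=hK(x)(U-I)\ee=0$.
\end{proof}

\subsection{From points to solutions}

\begin{lemma}\label{backward}
If $x\in\PPP$, then $x\in W\varphi(0)$ for some $u\in W$ and some $u$-solution
$\varphi$.
\end{lemma}

\begin{proof}
Put $y=f(x)$. By \eqref{U-basics}, the fiber of $f$ over $y+s\ee$ consists of
regular points when $s\neq0,-1$. The set $S\setminus\{0,(-1)_+,(-1)_-\}$ is
simply connected, so on it the map $s\mapsto y+s\ee$ has a continuous lift
$\varphi$ through $f$, holomorphic off the slit. This lift extends
continuously to the three missing points, because $f$ is proper with finite
fibers and these points have small connected punctured neighborhoods. So
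$\varphi$ is a branch, and $x\in W\varphi(0)$.

With $\tau=s^{-1/h}$, homogeneity gives
$$
f(\tau\varphi(s))=\ee+(\tau^{d_1}y_1,\ldots,\tau^{d_n}y_n)^T.
$$
Near $\ee$, the map $f$ has one holomorphic local inverse through each point
$wv$. By connectedness, a single one of them produces $\tau\varphi(s)$ for all
large $|s|$. Thus $\tau\varphi(s)=wv+O(\tau)$ for some $w$. After replacing
$\varphi$ by $w^{-1}\varphi$, the difference $\varphi(s)-s^{1/h}v$ is bounded.

On each of the intervals $(-1,0)$ and $(-\infty,-1)$, the maps $\varphi_+$ and
$\varphi_-$ lift the same path through the covering. So there are $u,g\in W$
with $\varphi_-=u\varphi_+$ on the first interval and $\varphi_-=g\varphi_+$
on the second. By continuity, these relations also hold at the endpoints.
Letting $s\to-\infty$ gives $gv=\omega^{-1}v=cv$. Since $v$ is regular, $g=c$.
\end{proof}

\subsection{The bijection}
By Proposition~\ref{existence} and Lemma~\ref{forward}, the map $F$ is well
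defined, and its values lie in $\PPP$ and are fixed by $\Theta_0$. By
Lemmas~\ref{backward} and~\ref{forward}, it maps onto $\PPP$.

For injectivity, suppose that $w\varphi_u(0)=w'\varphi_{u'}(0)$. By
Lemma~\ref{liouville}(ii), both solutions lift the same map
$s\mapsto y+s\ee$, and by \eqref{U-basics} their values are regular for
$s\neq0,-1$. So $\varphi_{u'}=g\varphi_u$ for some $g\in W$. Their growth at
infinity forces $gv=v$, so $g=1$. Evaluating \eqref{jumps} at $s=-\frac12$
gives $u=u'$. Finally $w^{-1}w'$ fixes $\varphi_u(0)$, so it lies in
$W_{V^u}$ by Lemma~\ref{forward}.

Clearly $F$ commutes with $W$. As for $C$, the branch $\omega c\varphi_u$ is a
$cuc^{-1}$-solution, because $\omega cv=v$. It therefore equals
$\varphi_{cuc^{-1}}$, and
$$
F([wc^{-1},cV^u])=wc^{-1}\varphi_{cuc^{-1}}(0)=\omega\,w\varphi_u(0)
=\omega F([w,V^u]).
$$
This proves the proposition. \qed

\section{Proof of Proposition~\ref{reduced}}\label{reduced-section}

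It remains to study the zeros and fixed points of
$\Theta_0=(\theta_1,\ldots,\theta_n)$. We treat $\Theta_0$ and $\Theta_0-\xx$
as vector fields,
$$
\delta=\sum_i\theta_i\frac{\partial}{\partial x_i},\qquad
Z=\sum_i(\theta_i-x_i)\frac{\partial}{\partial x_i},
$$
and compute how they move the eigenvalues of $U$.

\subsection{Differentiating the eigenvalues}
Define invariants $p_0,\ldots,p_n$ by
$$
P(z):=\det\bigl(I+(z-1)U\bigr)=\sum_{k=0}^np_kz^k.
$$

\begin{lemma}\label{flow}
One has
$$
\delta(\tr U^k)=hk\tr U^{k+1}\quad(k\geq1),\qquad
Z(p_k)=h(\tr U-k)\,p_k\quad(0\le k\le n).
$$
\end{lemma}

\begin{proof}
By \eqref{U-basics} and \eqref{Theta-formula}, $J\Theta_0=hU^2\ee$ and
$Jx=hU\ee$. So on functions of $y=f(x)$, the operators $\delta$ and $Z$ act as
the vector fields $hU^2\ee$ and $h(U^2-U)\ee$. It suffices to work on the dense
open set of $y$ where $U(y)$ has the largest number of distinct eigenvalues.
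There the distinct eigenvalues are locally holomorphic, with constant
multiplicities. Let $\lambda$ be one of them, and write $d\lambda$ as a row
vector. We claim that
$$
d\lambda\cdot\ee=1,\qquad d\lambda\cdot(U-\lambda I)=0.
$$

The first identity follows from $U(y+s\ee)=U(y)+sI$. The same formula shows
that $d\lambda$ and $U-\lambda I$ are unchanged by translation along $\ee$. So
we need only check the second identity at a point $y$ with $\lambda(y)=0$.
Then $y=f(x)$ for some $x$ on a reflecting hyperplane $H$. Now $\det U$
vanishes on $f(H)$, while the other eigenvalues are nonzero near $y$. Hence
$\lambda\circ f$ vanishes on $H$ near $x$. The columns of $K(x)$ lie in
$V^{W_x}\subseteq H$, so $d\lambda\cdot U=d(\lambda\circ f)\cdot K=0$. This
proves the claim.

It follows that $\delta\lambda=h\lambda^2$ and $Z\lambda=h(\lambda^2-\lambda)$.
The former gives the formula for $\delta(\tr U^k)$. The latter can be written
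as
$$
Z\bigl(1+(z-1)\lambda\bigr)
=h\Bigl(\lambda-z\frac{d}{dz}\Bigr)\bigl(1+(z-1)\lambda\bigr).
$$
The product rule then gives $ZP=h(\tr U-z\frac{d}{dz})P$. Compare coefficients
of $z^k$.
\end{proof}

\subsection{Zeros and fixed points}
Suppose that $\Theta_0(x)=0$. By Lemma~\ref{flow}, $\tr U^k$ vanishes at $x$
for all $k\geq2$. So $U(f(x))$ is nilpotent, and $x\in\PPP$. By
Proposition~\ref{bijection}, $x=\Theta_0(x)=0$.

Suppose next that $\Theta_0(x)=x$. By Lemma~\ref{flow}, $p_k(x)=0$ unless
$k=\tr U(f(x))$. As $P(1)=1$, we get $P(z)=z^r$ at $x$ for some $r$. Each
factor $1-\lambda+\lambda z$ of $P(z)$ is then a monomial, so $x\in\PPP$.

\subsection{Simplicity}
Keep this fixed point $x$ and this integer $r$, and let
$\mathfrak a\subseteq\CC[V]$ be the ideal generated by the $p_k$ with
$k\neq r$. The argument just given puts its zero set inside $\PPP$, which is
finite by Proposition~\ref{bijection}. So we may choose an integer $N\geq2$
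larger than $\dim\CC[V]/\mathfrak a$.

Let $\mm$ be the maximal ideal of $x$. Since $Z$ vanishes at $x$, it acts as a
derivation of the finite-dimensional algebra $R=\CC[V]/\mm^N$. Its action on
$\mm/\mm^2$ is the transpose of $d(\Theta_0)_x-I$. The element $p_r$ is a unit
in $R$, and Lemma~\ref{flow} gives
\begin{equation}\label{eigenfunctions}
Z(p_k/p_r)=h(r-k)\,p_k/p_r.
\end{equation}

Suppose that $x$ is not simple. Then there are generalized eigenvectors
$z_1,\ldots,z_n\in\mm R$ for $Z$ that give a basis of $\mm/\mm^2$, where $z_1$
has eigenvalue $0$. The monomials in the $z_i$ of degree less than $N$ form a
basis of $R$. By the Leibniz rule they are generalized eigenvectors, and their
eigenvalues add under multiplication. In particular $1,z_1,\ldots,z_1^{N-1}$
have eigenvalue $0$. By \eqref{eigenfunctions}, none of these appears in
$p_k/p_r$ when $k\neq r$. Therefore $\mathfrak aR\subseteq(z_2,\ldots,z_n)$,
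and $\CC[V]/\mathfrak a$ surjects onto $R/(z_2,\ldots,z_n)$. The latter has
dimension $N$, contrary to the choice of $N$.

This proves Proposition~\ref{reduced}, and with it the Main Theorem. \qed

\section{Open Problems}

Rhoades \cite{RhoadesFuss} formulated the conjecture for hsops of degree
$kh+1$, with multichains in $NC(W)$ in place of single elements.

\begin{problem}
Adapt the boundary value problem to this setting, and to other degrees coprime
to $h$.
\end{problem}

By Corollary~\ref{all-reduced} and Example~\ref{counterexample}, what is left
of the strong version is a question about $\Theta$ alone.

\begin{problem}
Describe the hsops whose parking locus is not reduced.
\end{problem}

\end{document}
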